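# Cluster monomials are non-elliptic webs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fomin and Pylyavskyy conjectured that Kuperberg's basis of non-elliptic $\mathrm{SL}_3$ webs contains all cluster monomials, and that two cluster variables are compatible exactly when their product is a web. We prove both statements, up to the sign of a web, for all Grassmannians $\mathrm{Gr}(3,n)$, for Fomin and Pylyavskyy's rings of invariants of vectors and covectors, and for all marked surfaces without punctures. The proof uses an intersection number of webs, which we show satisfies the tropical exchange relations in every seed. We also prove Fraser and Pylyavskyy's conjecture on the weights of clusters at punctures, for all $\mathrm{SL}_k$.

## 1. Introduction

For $\mathrm{SL}_2$, the cluster monomials of an unpunctured surface are the collections of noncrossing arcs [FST]. Fomin and Pylyavskyy proposed an $\mathrm{SL}_3$ analogue [FoP1, Conjectures 9.1–9.3], [FoP2]. Every cluster monomial should be a single non-elliptic web, and two cluster variables should be compatible if and only if their product is such a web. Fraser and Pylyavskyy [FrP] extended this program to punctured surfaces and higher rank.

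**Previous results.** The conjecture was checked in finite type, and Fraser proved it for $\mathrm{Gr}(3,9)$ [Fr]. Two once-punctured polygons are treated in [FrP]. On any unpunctured surface, Ishibashi and Yuasa realized the clusters attached to triangulations by webs [IY]. There is also computational evidence in low degree [B+].

To my knowledge, no case of infinite mutation type was known, for instance $\mathrm{Gr}(3,10)$. Cluster monomials are known to lie in dual canonical bases [KKKO, Q1], but the web basis is not dual canonical [KK].

**Theorem A.** *Consider any of the following cluster algebras.*

1. *The homogeneous coordinate ring of $\mathrm{Gr}(3,n)$ with Scott's cluster structure [Sc].*
2. *The ring $R_\sigma$ of $\mathrm{SL}_3$-invariants of $n\ge5$ vectors and covectors with non-alternating signature $\sigma$, with the cluster structure of [FoP1].*
3. *The Fock–Goncharov cluster algebra $\mathscr A(\mathrm{SL}_3,S)$ [FG], or its Grassmannian version $\mathscr A'(\mathrm{SL}_3,S)$ [FrP], for a triangulable marked surface $S$ without punctures.*

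*Then:*

*(a) Every cluster monomial is, up to sign, the invariant of a single non-elliptic web.*

*(b) A product of two cluster monomials is a cluster monomial if and only if it is, up to sign, the invariant of a single non-elliptic web.*

Section 3 defines a normalized intersection number $I(L,W)$ of non-elliptic webs. By Theorem A, it can be evaluated on cluster variables.

**Theorem B.** *Let $S$ be unpunctured with at least two marked points, and let $W$ be a non-elliptic web. Every exchange relation $xx'=\prod x_i^{m_i}+\prod x_i^{m_i'}$ of $\mathscr A(\mathrm{SL}_3,S)$ satisfies*
$$I(x,W)+I(x',W)=\max\Big(\sum m_iI(x_i,W),\ \sum m_i'I(x_i,W)\Big).$$
*For any cluster $(x_i)$, the invariant of $W$ is determined by its weight and the numbers $I(x_i,W)$.*

Coordinates of this kind were known for triangulations and their flips [DS, SSW].

The last result is independent of the others. It proves the third main conjecture of [FrP] (Conjecture 5.4), previously known for $k=2$ and in three examples.

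**Theorem C.** *Let $x,z$ lie in one cluster of $\mathscr A(\mathrm{SL}_k,S)$ or $\mathscr A'(\mathrm{SL}_k,S)$, and let $\lambda,\mu$ be their weights at a puncture. Suppose that $\lambda,\mu$ lie in no common closed Weyl chamber. Then $\lambda-\mu=e_a-e_b$ and $\mu=(a\,b)\lambda$ for some $a,b$. No other variable of the cluster has weight $\lambda$ or $\mu$ at that puncture.*

I do not prove the companion conjecture that cluster variables are also tree diagrams. Nor do I prove the web statement for punctured surfaces or for $k>3$.

**Method and credit.** The topological step is that skein reduction never increases intersection numbers. The algebraic step is a general criterion, Theorem 4.1, for a basis to contain all cluster monomials. It needs no positivity or categorification.

The weighted crossing count is that of Shen, Sun and Weng [SSW], and the curvature count goes back to Kuperberg [Ku]. The axioms for $I$ are modelled on the $\Lambda$-invariant of [KKKO] and on Cao's tropical invariant [C]. The duality $L\mapsto L^\vee$ is a diagrammatic form of the Donaldson–Thomas transformation of [GS]. The use of products of cluster variables and their duals follows Qin [Q1].

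## 2. Webs

In Sections 2–5, $S$ is a compact connected oriented surface with a finite set $M\subset\partial S$ meeting every boundary component. We assume that $|M|\ge2$ and that $S$ is not a bigon. Thicken each marked point to a short boundary interval, its *gate*. The complementary boundary intervals are the *gaps*.

A *decorated local system* is a flat $\mathrm{SL}_3$-bundle with a vector $v_p$ and a covector $u_p$ at each gate $p$, such that $u_p(v_p)=0$.

A *diagram* is an oriented graph drawn on $S$ with transverse crossings. Its interior vertices are trivalent sinks or sources, and closed loops are allowed. Its ends, called *legs*, lie in gates. A leg has type $v$ if it leaves its gate and type $u$ if it enters it. A *web* is a diagram without crossings.

Feed $v_p$ or $u_p$ into each leg, transport along the edges, and take determinants at the vertices. This gives the *invariant* of the diagram. Up to sign, it depends only on the homotopy class of the diagram. Let $R^+$ be the $\mathbb C$-algebra spanned by these invariants.

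The *weight* $\operatorname{wt}D\in(\mathbb Zv\oplus\mathbb Zu)^M$ counts the legs of each type at each gate. We pair weights gate by gate, using
$$\langle v,v\rangle=\langle u,u\rangle=2,\qquad\langle u,v\rangle=\langle v,u\rangle=1 .$$

### Curvature and skein relations

Cut a compact surface $F$ along an embedded trivalent graph whose ends lie on $\partial F$. Call the pieces *regions*. If a region $P$ has $\nu$ corners at trivalent vertices and $j$ boundary arcs on $\partial F$, put
$$\kappa(P)=6\chi(P)-\nu-3j .$$
If the graph has $n$ trivalent vertices and $e$ ends, then $\sum\chi(P)=\chi(F)+(n+e)/2$, $\sum\nu=3n$ and $\sum j=e$. Hence
$$\sum_P\kappa(P)=6\chi(F).\tag{2.1}$$
A disc region with $j=1$ and $\nu=0,1,2$ is called a U, a Y or an H. These have $\kappa=3,2,1$ respectively. The arc of such a region on $\partial F$ is its *base*.

A web is *non-elliptic* if each of its regions with $\kappa>0$ contains a gap. The following skein relations write any invariant as an integer combination of invariants of non-elliptic webs. We suppress signs.

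- A crossing is the sum of its oriented smoothing and its resolution into a sink and a source joined by an edge.
- A loop bounding a disc region is removed, with a factor $3$. A bigon is collapsed, with a factor $2$.
- A square is the sum of its two resolutions. Each resolution deletes two opposite sides and reverses the other two.
- A U or a Y based on a gate gives $0$. An H based on a gate is removed by deleting its middle edge and reversing its two legs.

Suppose two oppositely oriented components of a web are loops cobounding an annular region, or arcs cobounding a rectangular region whose other sides lie in gates. Reversing both is called a *swap*. It does not change the invariant.

### Known facts

**(F1)** The invariants of non-elliptic webs, taken up to isotopy and swaps, form a basis of $R^+$. See [Ku, SW, FS, IY], and [IOS] for the identification of the skein algebra with an algebra of functions.

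**(F2)** An ideal triangulation gives a seed of $\mathscr A(\mathrm{SL}_3,S)$ [FG]. Its cluster consists of the two oriented arcs $a_{ij}=u_j(v_i)$ and $a_{ji}$ along each edge $ij$, and the tripod $T_{ijk}=\det(v_i,v_j,v_k)$ in each triangle. The $2|M|$ boundary arcs are frozen. For a triangle $123$, and a quadrilateral $1234$ with diagonal $13$, both labelled in positive cyclic order, the ratios of the two exchange monomials are
$$\hat y(T_{123})=\frac{a_{12}a_{23}a_{31}}{a_{21}a_{32}a_{13}},\qquad \hat y(a_{13})=\frac{a_{43}T_{123}}{a_{23}T_{134}}.\tag{2.2}$$
Every monomial in this cluster is, up to sign, a non-elliptic web made of parallel arcs and honeycombs. See [IY] and [FoP1, Theorem 10.9].

**(F3)** Let $R$ be $R^+$ with the boundary arcs inverted. Then $R$ is the cluster algebra $\mathscr A(\mathrm{SL}_3,S)$ over $\mathbb C$, with frozen variables inverted [IOS, Theorem 2].

Throughout, clusters include the frozen variables. Adding a boundary arc to a non-elliptic web gives a non-elliptic web. So $R$ has a basis $\mathcal B$ consisting of frozen Laurent monomials times non-elliptic webs without boundary arcs. Its structure constants are integers. We identify non-elliptic webs with their invariants.

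## 3. The intersection number

Let $\rho$ be a diffeomorphism of $S$, supported in a thin collar, that slides each gate forward onto the next gap and each gap onto the next gate. Isotopies always preserve each gate and each gap.

For transverse oriented graphs $\Gamma$ and $D$, each crossing of $\Gamma$ with $D$ has one of two signs. Accordingly we give it *cost* $1$ or $2$. The convention is that dragging the end of a leg $l$ of $\Gamma$ forward past a leg $l'$ of $D$ creates a crossing of cost $\langle l,l'\rangle$, the pairing of their types.

Let $c(\Gamma,D)$ be the total cost. Reversing one strand, or exchanging $\Gamma$ and $D$, interchanges the two costs of a crossing. For non-elliptic webs define
$$i(L,W)=\min c(\rho L,W),$$
where the minimum is over isotopies.

Reversing the orientation of $S$ replaces $\rho$ by $\rho^{-1}$ and exchanges the arguments of $c$. It therefore exchanges the arguments of $i$. So each statement about $i$ has a *mirror* version with the arguments exchanged.

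**Lemma 3.1.** *Let $L$ be non-elliptic and $\Gamma=\rho L$. Let $W$ be any web transverse to $\Gamma$, and let $F$ be a region of $W$. There is an isotopy of $\Gamma$, not increasing $c(\Gamma,W)$, after which the following holds.*

*(a) If $F$ is a bigon, then $\Gamma$ misses $F$.*

*(b) Suppose $F$ is a square, an H based on a gate, the rectangle of a swap, or the quadrilateral between a boundary arc and its gap. Then $\Gamma\cap F$ is a possibly empty family of disjoint arcs joining two opposite sides.*

*(c) If $F$ is the annulus of a swap, then as many edges of $\Gamma$ enter $F$ as leave it.*

In the last case of (b), the four sides are the arc, the gap and two pieces of gates.

*Proof.* We may assume that $\Gamma$ meets $F$. Cut $F$ along $\Gamma$. Since $L$ is non-elliptic, every region with $\kappa>0$ is a U, a Y or an H. If its base lies in $W$, we can remove it in the following cases.

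| Region | Vertices of $W$ in the base | Move | Cost before | Cost after |
|---|---|---|---|---|
| U | 0 | push it across the base | $1+2$ | $0$ |
| Y | 0 | push its vertex across the base | $1+1$ or $2+2$ | $2$ or $1$ |
| H | 0 | push both vertices across the base | $1+2$ | $1+2$ |
| U | 1 | push it across the vertex of $W$ | $1+1$ or $2+2$ | $2$ or $1$ |
| Y | 1 | slide its vertex out along one arm, then push the other arm across the vertex of $W$ | $1+2$ | $1+2$ |

The costs follow because the three edges at a vertex all point in or all point out. Thus a strand circling a vertex crosses its edges at one cost, and a strand circling the other way crosses them at the other cost.

No move increases the cost. Each move lowers the number of vertices of $\Gamma$ in $F$ plus the number of points of $\Gamma\cap\partial F$. So we may assume that no move applies.

*Cases (a) and (b).* Suppose $\Gamma$ still meets $F$. Let $P$ be a region with $\kappa(P)>0$ whose base contains $m$ corners of $F$.

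We cannot have $m=0$. The base would lie in an edge of $W$, where a move applies, or in a gap, which is impossible because $L$ is non-elliptic. Since $\Gamma$ avoids gates, the two corners of a side in a gate belong to the same region. So if $m=1$, the corner is a vertex of $W$, and $P$ is an H. In every case
$$\kappa(P)\le 3m/2,$$
with equality only for a U with $m=2$.

The total curvature is $6$ by (2.1). This is impossible with two corners, which proves (a). With four corners, there must be exactly two positive regions, each a U containing two corners, and all other regions have $\kappa=0$. A region with $\kappa=0$ that borders a vertex-free arc of $\Gamma\cap F$ has $\nu=0$ and $j=2$, so it is a rectangle. Hence the two U's are joined by a chain of rectangles. This proves (b).

*Case (c).* There are no corners, so no positive region remains. By (2.1), every region has $\kappa=0$. The possibilities are hexagons, half-hexagons ($\nu=3$, $j=1$), rectangles and annuli. The last two kinds border only vertex-free components, and the first two never do. So either $\Gamma\cap F$ has no vertices, and (c) is clear, or all regions are hexagons and half-hexagons.

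In the second case, realize the regions as regular Euclidean hexagons, and halves of these cut through the midpoints of opposite sides. Then $F$ is a flat annulus with geodesic boundary, hence a right cylinder. At each vertex exactly one edge is parallel to the axis, and all edges meeting $\partial F$ are parallel to the axis. The remaining edges form a $2$-regular bipartite graph on the vertices in $F$. So $F$ contains equally many sinks and sources, which gives (c). ∎

**Proposition 3.2.** *Let $L$ and $W$ be non-elliptic webs.*

*(a) The number $i(L,W)$ is unchanged by swaps in either argument.*

*(b) If $W$ occurs in the basis expansion of a diagram $D$ transverse to $\rho L$, then $i(L,W)\le c(\rho L,D)$.*

*(c) Let $b$ be a boundary arc along the gap following $p$, and let $\omega$ be the type of its leg at the start of that gap. Then $i(L,bW)=i(L,W)+\langle\operatorname{wt}_pL,\omega\rangle$.*

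*(d) Let $L'$ be $\rho^2L$ with all edges reversed. Then $i(L,W)=i(W,L')$.*

*Proof.* In a square, an H based on a gate, or the region of a swap, two opposite sides lying in the web are oriented the same way around the region. An edge of $\Gamma$ entering across one of them and an edge leaving across one of them together cost $3$. This stays true when both sides are reversed. Lemma 3.1 now gives (a) in the second argument, and the mirror statement gives it in the first.

For (b), first resolve the crossings of $D$ in small discs that miss $\rho L$. This does not change the cost. Then remove elliptic regions one at a time. Deleting a loop does not increase the cost. Before removing a bigon, a square or an H, apply Lemma 3.1. By the previous paragraph, each resulting term costs no more than before. So $D$ is a combination of non-elliptic webs $U$ with $i(L,U)\le c(\rho L,D)$. By (F1), $W$ is one of them up to swaps.

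For (c), apply Lemma 3.1(b) to the web $b$ alone. In any position, $b$ costs at least as much as crossing once each leg of $\rho L$ in its gap. That cost is $\langle\operatorname{wt}_pL,\omega\rangle$. This proves $\ge$, and drawing $b$ close to the gap proves $\le$.

For (d), we have $c(\rho L,W)=c(\rho^2L,\rho W)=c(\rho W,L')$. ∎

Now define
$$I(L,W)=2\,i(L,W)-\langle\operatorname{wt}L,\operatorname{wt}W\rangle .$$
By (c) and its mirror, multiplying one argument by a boundary arc changes $I$ by a linear function of the weight of the other argument. So $I$ extends to $\mathcal B\times\mathcal B$, additively in frozen Laurent monomials.

**Proposition 3.3.** *The pairing $I$ has the following properties.*

**(I1)** *We have $I(1,\cdot)=I(\cdot,1)=0$. If $U\in\mathcal B$ occurs in the product of $W,W'\in\mathcal B$, then for all $L\in\mathcal B$,*
$$I(L,U)\le I(L,W)+I(L,W'),\qquad I(U,L)\le I(W,L)+I(W',L).$$

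**(I2)** *For each $L\in\mathcal B$ there are $L^\vee,{}^\vee\!L\in\mathcal B$, both of weight $-\operatorname{wt}L$, such that for all $W\in\mathcal B$,*
$$I(W,L^\vee)=I(L,W),\qquad I({}^\vee\!L,W)=I(W,L).$$

*Proof.* For (I1), we may clear frozen denominators. Put each of $W$ and $W'$ in minimal position with respect to $\rho L$, and apply Proposition 3.2(b) to their superposition. The second inequality is the mirror statement.

For (I2), first let $L$ be a web. For each leg of $L$, take the boundary arc along the following gap whose leg at the start of that gap has the same type. Let $\beta(L)$ be the product of these arcs. Then
$$\operatorname{wt}\beta(L)=\operatorname{wt}L+\operatorname{wt}L',\qquad i(W,\beta(L))=\langle\operatorname{wt}W,\operatorname{wt}L\rangle.\tag{3.1}$$
Put $L^\vee=L'/\beta(L)$. Proposition 3.2(d) gives
$$I(W,L^\vee)=I(W,L')-I(W,\beta(L))=2\,i(L,W)-\langle\operatorname{wt}W,\operatorname{wt}L\rangle=I(L,W).$$
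For a boundary arc $b$, the element $b^\vee$ is a frozen Laurent monomial. So the definition extends multiplicatively to $\mathcal B$. The mirror construction gives ${}^\vee\!L$. ∎

## 4. A criterion for a basis to contain all cluster monomials

This section is purely algebraic. Let $R$ be a skew-symmetric cluster algebra of geometric type over $\mathbb C$, with frozen variables inverted. Assume the following.

- $R$ is graded by a lattice of weights, and all cluster variables are homogeneous. The weights in one cluster, hence in every cluster, span a space whose dimension is the number of frozen variables.
- $\mathcal B$ is a homogeneous basis of $R$ that contains $1$ and has integer structure constants.
- $I:\mathcal B\times\mathcal B\to\mathbb Z$ satisfies (I1) and (I2). We ignore signs in its arguments.

Let $t$ be a seed with cluster $x_1,\dots,x_n\in\pm\mathcal B$. Write $b_k\in\mathbb Z^n$ for the columns of its exchange matrix, and $\hat y_k=x^{b_k}$. Put
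$$\deg_tW=(I(x_i,W))_i\in\mathbb Z^n,$$
and order $\mathbb Z^n$ componentwise. By (I1), this degree filters the ring $\mathbb Z\mathcal B$.

Let $\operatorname{gr}_t$ be the associated graded ring. It has basis $\mathcal B$, and its product $W*W'$ is the part of $WW'$ of degree exactly $\deg_tW+\deg_tW'$. Define $\operatorname{gr}_t^{\rm op}$ in the same way from the numbers $I(W,x_i)$.

Fix $d>0$. Call $t$ *adapted* if:

- **(A1)** every monomial $x^a$ with $a\in\mathbb N^n$ lies in $\pm\mathcal B$;
- **(A2)** the bilinear form $\Lambda(e_i,e_j)=I(x_i,x_j)$ is skew-symmetric, and $\Lambda(e_i,b_k)=d\,\delta_{ik}$;
- **(A3)** every $x_j$ is a unit in both $\operatorname{gr}_t$ and $\operatorname{gr}_t^{\rm op}$.

All hypotheses are preserved by transposing $I$ and negating all exchange matrices. So each conclusion has a transposed version.

**Theorem 4.1.** *If one seed is adapted, then every seed is adapted. In particular, every cluster monomial lies in $\pm\mathcal B$. For each $W\in\mathcal B$, the numbers $I(x,W)$ satisfy all tropical exchange relations.*

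We first describe the basis in an adapted seed. An *exponent* of $f\in R$ is a vector $h$ such that $x^h$ occurs in the Laurent expansion of $f$.

**Lemma 4.2.** *Let $t$ be adapted. Then $\mathcal B$ can be indexed as $\{W_g\}_{g\in\mathbb Z^n}$ so that the following hold.*

*(a) $W_g$ is the unique basis element with weight $\operatorname{wt}x^g$ and with $I(x_i,W_g)=\Lambda(e_i,g)$ for all $i$.*

*(b) $W_g*W_{g'}=\pm W_{g+g'}$.*

*(c) The monomial $x^g$ occurs in $W_g$ with coefficient $\pm1$. Every exponent $h$ of $W_g$ satisfies $\Lambda(e_i,h)\le\Lambda(e_i,g)$ for all $i$.*

*(d) For every nonzero homogeneous $f\in R$ and every $i$,*
$$\max_{W\text{ occurring in }f}I(x_i,W)=\max_{h\text{ exponent of }f}\Lambda(e_i,h).$$

*Proof.* The vectors $b_k$ have weight zero, and they are linearly independent by (A2). By the assumption on weights, they span all vectors of weight zero over $\mathbb Q$. By (A2) again, a vector $h$ is determined by $\operatorname{wt}x^h$ and the numbers $\Lambda(e_i,h)$.

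A $*$-product of the units $x_j$ is nonzero. The corresponding ordinary product is a single basis element up to sign, so the two products agree. Hence $I(x_i,x^a)=\Lambda(e_i,a)$ for $a\in\mathbb N^n$.

Let $W\in\mathcal B$, and choose $N\in\mathbb N^n$ such that $x^NW$ is a polynomial in the cluster. By (A1), this polynomial is its basis expansion. All its terms have degree at most $\deg_tx^N+\deg_tW$. Since $x^N*W\neq0$, some term $c\,x^{N+g}$ attains this degree. By the first paragraph, only one term does. So $W$ has the weight and degree stated in (a), and the inequalities in (c) hold.

Suppose two basis elements gave the same $g$. For a common $N$, their $*$-products with the unit $x^N$ would be proportional, which is impossible. Thus each piece of $\operatorname{gr}_t$, graded by weight and degree, has rank at most one. For every $g\in\mathbb Z^n$, the corresponding piece contains the unit $x^g$ of $\operatorname{gr}_t$, and a unit generates its piece over $\mathbb Z$. So $W_g=\pm x^g$ in $\operatorname{gr}_t$. This gives $c=\pm1$ and proves (a)–(c).

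In (d), the inequality $\ge$ follows from (c). Conversely, let $W$ occur in $f$. Choose $W_g$ occurring in $f$ whose degree is maximal subject to being at least $\deg_tW$. By (a) and (c), no other basis element occurring in $f$ contains $x^g$. So $g$ is an exponent of $f$, and $\Lambda(e_i,g)\ge I(x_i,W)$. ∎

*Proof of Theorem 4.1.* Let $t$ be adapted and let $t'$ be its mutation at $k$. Write
$$x_kx'=x^{m_+}+x^{m_-},\qquad m_+-m_-=b_k .$$
The $k$-th coordinates of $m_\pm$ are zero.

**Step 1: (A1) holds for $t'$.** Let $f=(x')^ax^c$, where $a\in\mathbb N$, $c\in\mathbb N^n$ and $c_k=0$. In the seed $t$,
$$f=x^{h_0}(1+\hat y_k)^a,\qquad h_0=c+a(m_--e_k).$$
Let $W$ occur in $f$, and let $h$ be an exponent of $W$. By Lemma 4.2(d) and its transpose, $\Lambda(e_i,h)$ lies between the minimum and maximum of $\Lambda(e_i,\cdot)$ on the exponents of $f$. So
$$\Lambda(e_i,h-h_0)=0\quad(i\ne k),\qquad 0\le\Lambda(e_k,h-h_0)\le ad .$$
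Since $h-h_0$ has weight zero, $h=h_0+sb_k$ with $s\in[0,a]$.

Write $\hat y_k=\zeta^r$, where $\zeta$ is a primitive Laurent monomial and $r\ge1$. Then $W=x^{h_0}P(\zeta)$ for a polynomial $P$ of degree at most $ra$. Equivalently,
$$W=f\cdot\frac{P(\zeta)}{(1+\zeta^r)^a}.$$
In the seed $t'$, the element $W$ is a Laurent polynomial, while $f$ and $\zeta$ are Laurent monomials. So $(1+\zeta^r)^a$ divides $P$, and $W$ is a scalar multiple of $f$. The scalar is $\pm1$ by Lemma 4.2(c).

**Step 2: the tropical exchange relation.** Put
$$\varphi(g)=I(x',W_g),\qquad\psi(g)=\max_\pm\Lambda(m_\pm-e_k,\,g).$$
We claim that $\varphi=\psi$. Since $\Lambda(m_+-m_-,g)=-dg_k$, the function $\psi$ is linear on each of the half-spaces $g_k\ge0$ and $g_k\le0$. The function $\varphi$ is subadditive, by (I1) and Lemma 4.2(b), and $\varphi(0)=0$.

Lemma 4.2(d) and its transpose, applied to $x'$, give
$$I(x',x_j)=\psi(e_j),\qquad I(x_j,x')=\psi(-e_j).\tag{4.1}$$
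By (I2) and Lemma 4.2(a), $W_{-e_j}=x_j^\vee$. Hence $\varphi(-e_j)=I(x',x_j^\vee)=I(x_j,x')$. So $\varphi$ and $\psi$ agree on all vectors $\pm e_j$. Every $g$ is a sum of such vectors lying in one of the two half-spaces. Therefore $\varphi\le\psi$.

If $h_k=0$, then
$$\varphi(g+h)\le\varphi(g)+\psi(h),\qquad\varphi(g)\le\varphi(g+h)-\psi(h),$$
while $\psi(g+h)=\psi(g)+\psi(h)$. So the nonnegative function $\psi-\varphi$ depends only on $g_k$, and it vanishes when $g_k=0$.

Direct calculation gives
$$\psi(e_k)=\psi(m_-)=\Lambda(m_-,e_k),\qquad\psi(m_+-e_k)=0.\tag{4.2}$$
Let $a>0$. By Step 1, $(x')^a=\pm W_{a(m_+-e_k)}$. The basis element $\pm x^{am_-}$ occurs in $x_k^a(x')^a$. Thus
$$\varphi(ae_k)+\varphi\big(a(m_+-e_k)\big)\ \ge\ \varphi(am_-)=\psi(ae_k)+\psi\big(a(m_+-e_k)\big).$$
So $\psi-\varphi$ also vanishes when $g_k=\pm a$, which proves the claim. It says that for all $W\in\mathcal B$,
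$$I(x_k,W)+I(x',W)=\max_\pm\sum_i(m_\pm)_i\,I(x_i,W).\tag{4.3}$$

**Step 3: (A2) holds for $t'$.** For $j\ne k$, equation (4.1) gives
$$I(x',x_j)=\Lambda(m_+-e_k,e_j)=-I(x_j,x').$$
Step 2 gives $I(x',x')=\psi(m_+-e_k)=0$. So the matrix of $I$ on the new cluster is obtained from $\Lambda$ by replacing $e_k$ with $m_+-e_k$. This is the mutation of a compatible pair, which preserves (A2) by [BZ, §3].

**Step 4: (A3) holds for $t'$.** By (4.3), $\deg_{t'}W$ determines $\deg_tW$. So a basis element is determined by its weight and its $t'$-degree. In particular, $1$ is the only one for which both vanish.

Let $j\neq k$. By (I2) and Step 3, $\deg_{t'}x_j^\vee=-\deg_{t'}x_j$. Hence the product of $x_j$ and $x_j^\vee$ in $\operatorname{gr}_{t'}$ is the coefficient of the basis element $1$ in $x_jx_j^\vee$. That coefficient is $\pm1$, by Lemma 4.2(b) for $t$. So $x_j$ is a unit in $\operatorname{gr}_{t'}$. As in the proof of Lemma 4.2, the monomial $x^{m_-}$ is a $*$-product of these units.

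By (4.2),
$$\deg_{t'}x_k+\deg_{t'}x'=\deg_{t'}x^{m_-}.$$
The element $x^{m_+}$ has the same weight as $x^{m_-}$, so it has a different degree. Thus $x_k*x'=x^{m_-}$ in $\operatorname{gr}_{t'}$, and $x'$ is a unit. The transposed argument treats $\operatorname{gr}^{\rm op}_{t'}$. ∎

## 5. The Fock–Goncharov cluster algebra

We return to the surface $S$ and fix a triangulation.

**Lemma 5.1.** *Let $x$ be an arc or a tripod of the triangulation cluster. Then $I(x,x)\le0$, and*
$$x\,x^\vee=\pm1+\big(\text{a combination of }U\in\mathcal B\text{ with }I(x,U)<0\big).$$

*Proof.* Let $x$ have $m$ legs, so $m=2$ or $3$, and let the disc $N$ be a thin neighbourhood of $x$. Draw three copies $x,\tilde x,\hat x$ in $N$, with ends in the cyclic order $1,\tilde1,\hat1,2,\tilde2,\hat2,\dots$. Represent $\rho x$ by $\Gamma=\rho\tilde x$. Represent the web $\beta(x)x^\vee$ by $\rho^2\hat x$ with its edges reversed.

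Let $\Sigma$ be the sum of $\langle l,l'\rangle$ over unordered pairs of distinct legs of $x$ in a common gate. Then
$$\langle\operatorname{wt}x,\operatorname{wt}x\rangle=2m+2\Sigma .$$
In the collar, each of $x$ and $\beta(x)x^\vee$ crosses $\Gamma$ at total cost $\Sigma$. Outside the collar, $x$ can be drawn at cost $m$: two arcs cross once at cost $2$, and two alternating tripods cross twice at cost $1+2$. So $i(x,x)\le m+\Sigma$, which means $I(x,x)\le0$.

Now expand the superposition of $x$ and $\beta(x)x^\vee$ inside $N$, away from the collar.

- For an arc, resolve the crossing. The smoothing joins each $j$ to $\hat\jmath$. The other term can be drawn so that only its middle edge crosses $\tilde x$, at cost at most $2<2m$.
- For a tripod, the product of the two determinants is a signed sum over the six matchings of $\{1,2,3\}$ with $\{\hat1,\hat2,\hat3\}$. The three sectors cut out by $\tilde x$ contain $\{\hat1,2\}$, $\{\hat2,3\}$ and $\{\hat3,1\}$. So an arc from $j$ to $\hat\jmath$, $\widehat{j+1}$ or $\widehat{j-1}$ can be drawn at cost $2$, $1$ or $0$ respectively. Every matching other than the identity costs less than $6=2m$.

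The term joining each $j$ to $\hat\jmath$ is homotopic to $\beta(x)$. Every other term has total cost less than $2m+2\Sigma$, which equals $i(x,\beta(x))$ by (3.1). Apply Proposition 3.2(b) to these terms and divide by $\beta(x)$. ∎

**Proposition 5.2.** *The triangulation seed is adapted, with $d=6$.*

*Proof.* Condition (A1) is part of (F2).

Draw the variables $x_i$ disjointly. Put $\Lambda_{ii}=0$. For $i\ne j$, put $\Lambda_{ij}=\sum\pm\langle l,l'\rangle$, summed over legs $l$ of $x_i$ and $l'$ of $x_j$ in a common gate, with sign $+$ when $l$ precedes $l'$. This matrix is skew-symmetric.

Applying $\rho$ to $x_i$ creates one crossing for each pair with sign $+$. So $I(x_i,x_j)\le\Lambda_{ij}$ for $i\neq j$, and Lemma 5.1 gives the same for $i=j$. That lemma also shows that $1$ occurs in $x_jx_j^\vee$. Hence
$$0\le I(x_i,x_j)+I(x_i,x_j^\vee)=I(x_i,x_j)+I(x_j,x_i)\le\Lambda_{ij}+\Lambda_{ji}=0 .$$
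Therefore $I(x_i,x_j)=\Lambda_{ij}$ and $\deg_tx_j^\vee=-\deg_tx_j$. Lemma 5.1 now says that $x_j*x_j^\vee=\pm1$. Together with the mirror statement, this proves (A3).

It remains to compute $\Lambda(e_i,b_k)$ from (2.2); compare [IY]. For a position in a gate, let $s$ be the weight of the legs of $\hat y_k$ after that position minus the weight of those before it. A leg $l$ at that position contributes $\langle l,s\rangle$. Parallel arcs pair to zero, so we may ignore their relative order. The legs of $\hat y_k$ in each corner of the triangle or quadrilateral have total weight zero. So the calculation can be done corner by corner, even when vertices or sides are identified in $S$.

For $\hat y(T_{123})$, each corner has $s=v-u$ on its two sides and $s=2(v-u)$ on the tripod. The tripod gets $3\langle v,2v-2u\rangle=6$. Each arc gets $\langle v+u,v-u\rangle=0$.

For $\hat y(a_{13})$, the values are as follows.

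| Corner | Positions in order | Values of $s$ |
|---|---|---|
| 1 | $14,\ T_{134},\ 13,\ T_{123},\ 12$ | $0,\ v,\ 2v,\ v,\ 0$ |
| 2 | $21,\ T_{123},\ 23$ | $0,\ -v,\ -v$ |
| 3 | $32,\ T_{123},\ 31,\ T_{134},\ 34$ | $u,\ 2u-v,\ 2u-2v,\ 2u-v,\ u$ |
| 4 | $43,\ T_{134},\ 41$ | $-v,\ -v,\ 0$ |

The arc $a_{13}$ gets $\langle v,2v\rangle+\langle u,2u-2v\rangle=6$. The arc $a_{31}$ gets $2-2=0$. Each tripod gets $\langle v,2u-v\rangle=0$, and each side arc gets $0$. This proves (A2). ∎

Theorem 4.1 now applies. **Theorem B** follows from (4.3) and Lemma 4.2(a). Every cluster monomial lies in $\pm\mathcal B$, and it remains to exclude frozen denominators.

**Lemma 5.3.** *Every cluster variable lies in $R^+$. Every factor in $R^+$ of a cluster monomial is a scalar times a monomial in the same cluster.*

*Proof.* Let $r$ be the rank of $\pi_1(S)$, and let $Q\subset\mathbb C^6$ be the quadric $u(v)=0$. By the first fundamental theorem of invariant theory,
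$$R^+=\mathbb C[\mathrm{SL}_3^r\times Q^M]^{\mathrm{SL}_3}.$$
The ambient ring is factorial with constant units, and $\mathrm{SL}_3$ is connected with no nontrivial characters. So $R^+$ is factorial.

A boundary arc $b$ is prime. Indeed, invariance under the centre forces one factor in any factorization of $b$ to have weight zero. That factor is a function of the local system alone, and $b$ vanishes for all decorations wherever it does. This can happen only if $b$ is a loop with central monodromy. Since $|M|\ge2$, such a loop is a free generator of $\pi_1(S)$, so the condition has codimension $8$. The factor is therefore constant.

We show by induction on mutations that the mutable variables lie in $R^+$ and are divisible by no boundary arc. This holds initially by (F1). Consider $x_kx'=x^{m_+}+x^{m_-}$. Since $x'\in R$ and $x_k$ is coprime to the boundary arcs, $x'\in R^+$. The ideal $bR^+$ is spanned by basis elements. The monomials $x^{m_\pm}$ are distinct basis elements up to sign, and they do not both lie in this ideal. So $b$ does not divide $x'$.

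A factor of a cluster monomial is a unit in the Laurent ring of that cluster, so it is a scalar times a Laurent monomial. Its mutable exponents are nonnegative by the Laurent property in the adjacent seeds. Its frozen exponents are nonnegative by the previous paragraph. ∎

*Proof of Theorem A for $\mathscr A(\mathrm{SL}_3,S)$ with $|M|\geq 2$.* A cluster monomial lies in $\pm\mathcal B\cap R^+$, so it is a non-elliptic web up to sign. This proves (a) and one direction of (b).

Conversely, let $f,f'$ be cluster monomials with $ff'=\pm W$ for some $W\in\mathcal B$. The right side of Lemma 4.2(d) is additive on products. So
$$I(x,W)=I(x,f)+I(x,f')$$
for every cluster variable $x$.

In any seed, write $f=\pm W_g$ and $f'=\pm W_{g'}$. By Lemma 4.2(c), $g$ and $g'$ are the usual $g$-vectors, for the pattern with exchange columns $-b_k$. Apply (4.3) to $f$, $f'$ and $W$. The two terms of the maximum differ by $6g_k$ for $f$ and by $6g_k'$ for $f'$. Additivity of the maximum forces $g_kg_k'\ge0$ for every mutable $k$.

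Cao, Fujita and Murakami proved Reading's conjecture in the following form [CFM, Theorem 1.3]: if the $g$-vectors of two cluster monomials satisfy these inequalities in every seed, then their product is a cluster monomial. This proves (b). ∎

## 6. Grassmannians and rings of invariants

A *subseed* is obtained from a seed by freezing some variables and then deleting some frozen variables that occur in no remaining exchange relation. Its mutations are mutations of the original seed, and its $g$-vectors are restrictions of the original ones. So both parts of the preceding proof apply to the cluster algebra of any subseed. The webs that arise have legs only of the types allowed by their weights.

For example, a surface with one marked point gives a subseed of the surface obtained by gluing a triangle to its boundary edge. This removes the assumption $|M|\ge2$ from Theorem A.

### The Grassmannian versions

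Fix a triangulation and a marked point $p$. List the far ends of the edges at $p$ in order as $q_0,\dots,q_s$, starting with the boundary edge to the next marked point. Put
$$a_i=u_p(v_{q_i}),\qquad T_i=\det(v_p,v_{q_{i-1}},v_{q_i}),\qquad E_i=\det(v_p,v_{q_0},v_{q_i}),$$
so that $E_1=T_1$. By (2.2), the quiver is the union, over all $p$, of the oriented triangles $a_{i-1}\to a_i\to T_i\to a_{i-1}$.

Mutate at $a_1,\dots,a_{s-1}$ in order. Just before the mutation at $a_i$, that vertex lies in the two triangles
$$a_0\to a_i\to E_i\to a_0,\qquad a_i\to a_{i+1}\to T_{i+1}\to a_i .$$
Apply $u_p$ to the linear relation among $v_p,v_{q_0},v_{q_i},v_{q_{i+1}}$. This gives
$$a_iE_{i+1}=a_0T_{i+1}+a_{i+1}E_i .$$
So the mutation replaces $a_i$ by $E_{i+1}$, and the two triangles by
$$a_0\to a_{i+1}\to E_{i+1}\to a_0,\qquad E_i\to E_{i+1}\to T_{i+1}\to E_i .$$

The triangles for different $p$ share only tripods, which are not mutated. So we can do this at every $p$. Afterwards, covectors occur only in the frozen variables $a_0,a_s$, and these occur only in the exchange relation of $E_s$. Freeze every $E_s$ and delete every $a_0$ and $a_s$.

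The resulting subseed is the triangulation seed with $u_p$ replaced by $v_p\times v_{q_0}$, with $a_0$ deleted and $a_1$ identified with $T_1$. For a triangulation that is taut in the sense of [FrP], this is the initial seed of $\mathscr A'(\mathrm{SL}_3,S)$ in [FrP, §3.5]. For the fan triangulation of an $n$-gon, it is the standard seed of $\mathrm{Gr}(3,n)$, with Plücker coordinates $P_{1,2,j}$, $P_{1,j,j+1}$ and $P_{j-1,j,j+1}$. This completes cases 1 and 3 of Theorem A.

### Vectors and covectors

Let $S$ be an $n$-gon with $n\ge5$. The signature $\sigma$ retains either $v_p$ or $u_p$ at each $p$, and $R_\sigma\subset R^+$ is the subring involving only the retained tensors.

**Lemma 6.1.** *Each of the substitutions $u_p\mapsto v_p\times v_{p+1}$ and $v_p\mapsto u_p\times u_{p+1}$ sends every cluster monomial of $R^+$ to zero or, up to sign, to a cluster monomial.*

*Proof.* Exchanging vectors and covectors is a cluster automorphism [GS], so it suffices to treat the first substitution. Choose a triangulation containing the triangle $(p-1,p,p+1)$, with tripod $T$. The only initial variables involving $u_p$ are the frozen variables $a_0=u_p(v_{p+1})$ and $a_1=u_p(v_{p-1})$. They occur only in the exchange relation of $T$, in different terms. The substitution sends $a_0\mapsto0$ and $a_1\mapsto\pm T$.

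Write the cluster monomial as $x^gF(\hat y)$, choosing the sign of the exchange matrix so that $a_0$ is in the numerator of $\hat y(T)$. It is polynomial in the frozen variables. Setting $a_0=0$ therefore gives either zero or $x^gF|_{\hat y(T)=0}$.

Qin's freezing theorem [Q2, §3] says that $x^gF|_{\hat y(T)=0}$ is a localized cluster monomial of the seed with $T$ frozen. Thus it is a Laurent monomial in a cluster reached without mutating $T$. The substitution fixes all variables of that cluster except $a_0$ and $a_1$. Replacing $a_1$ by $\pm T$ gives, up to sign, a Laurent monomial in that cluster which lies in $R^+$. Its exponents are nonnegative, as in Lemma 5.3. ∎

Since $\sigma$ is non-alternating, there is an $r$ with $\sigma(r)=\sigma(r+1)$. For $p=r+1,r+2,\dots,r$ in cyclic order, eliminate the unretained tensor at $p$ by the corresponding substitution. The composite is a homomorphism $\Phi:R^+\to R_\sigma$.

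In these terms, the seeds of [FoP1, §§6–8] are as follows. The special invariants attached to a triangulation are, up to sign, the images under $\Phi$ of its arcs and tripods. Each nonzero one is a product of irreducible special invariants. These factors form a cluster $\mathbf z$, whose cluster algebra is $R_\sigma$.

Apply Lemma 6.1 repeatedly to the product of the arcs and tripods with nonzero image. Together with Lemma 5.3, this shows that the elements of $\mathbf z$ are scalar multiples of variables in a single seed $t$ of $R$. The scalars are integers, because diagrams are integer combinations of non-elliptic webs. In each factorization they multiply to $\pm1$, so each is $\pm1$.

It remains to compare exchange relations. Let $z\in\mathbf z$ be mutable in $R_\sigma$, with exchange binomial $P$. Then $P/z\in R^+$. The element $z$ cannot be a boundary arc, because then $zR^+$ would be spanned by basis elements and would contain neither term of $P$. So $z$ is mutable in $t$, with some exchange binomial $P_0$.

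The Laurent property of $P/z$ in the mutation of $t$ at $z$ shows that $P_0$ divides $P$. Hence $P_0$ involves only variables of $\mathbf z$, and so $P_0/z\in R_\sigma$. The Laurent property in $R_\sigma$ now shows that $P$ divides $P_0$. Thus $P=\pm P_0$.

The columns of the two exchange matrices therefore agree up to sign. By skew-symmetry, this sign is constant on each connected component of the mutable quiver, and reversing a component does not change the clusters. The equalities $P=\pm P_0$ also show that the sign changes of the variables fix every exchange ratio. So they change all later cluster variables only by signs. Hence, up to signs, $R_\sigma$ has the clusters of a subseed of $t$. This completes the proof of Theorem A. ∎

## 7. Weights at punctures

*Proof of Theorem C.* For $k=2$ the statement follows from the description of tagged triangulations [FST], so let $k\ge3$. The symmetric group $S_k$ acts at the puncture by cluster automorphisms, and it permutes weights in the usual way. This is proved in [GS], with the remaining cases in [FrP, §4].

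The generator $s_i$ rescales the $i$-th step of the affine flag by a function $\mathcal W_i$ and changes nothing else. So it multiplies a function of weight $\nu$ by $\mathcal W_i^{\nu_i-\nu_{i+1}}$. By conjugation, *the transposition $(a\,b)$ fixes every homogeneous function whose weight satisfies $\nu_a=\nu_b$.*

Since $\lambda,\mu$ lie in no common closed chamber, there are $a,b$ with
$$r=\lambda_a-\lambda_b>0,\qquad s=\mu_b-\mu_a>0 .$$
Then $\tau=(a\,b)$ fixes $x^sz^r$. So the cluster monomials $(\tau x)^s(\tau z)^r$ and $x^sz^r$ are equal.

If a cluster monomial involves a variable outside a given cluster, then every term of its Laurent expansion in that cluster has a negative exponent [CKLP]. Hence $\{\tau x,\tau z\}=\{x,z\}$. Since $\tau\lambda\ne\lambda$, we get $\tau x=z$. Thus $\mu=\tau\lambda$ and $r=s$.

Let $y$ be a variable of the cluster whose weight satisfies $\nu_a\ne\nu_b$. The same argument, applied to $y$ and one of $x,z$, shows that $y$ is $\tau x$ or $\tau z$. So the functional $\nu\mapsto\nu_a-\nu_b$ vanishes on every variable of the cluster other than $x$ and $z$. In particular, no other variable has weight $\lambda$ or $\mu$.

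Finally, the subgroup generated by the weights of a cluster is unchanged by mutation, so it is $S_k$-stable. It contains $\omega_1$ or $\omega_1+\omega_{k-1}$, the weight of an initial variable on an arc at the puncture. The first two coordinates of either weight differ by $1$. So $\nu_a-\nu_b$ takes the value $1$ on this subgroup. All its values there are multiples of $r$. Hence $r=1$, and $\lambda-\mu=e_a-e_b$. ∎
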